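\documentclass[11pt,leqno]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ls}{\leqslant}
\newcommand{\gr}{\geqslant}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cH}{{\cal H}}
\newcommand{\diam}{{\rm diam}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\small

\title{\bf Inequalities for mixed volumes and coordinate projections of convex bodies are undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\footnotesize The Aleksandrov-Fenchel inequality, the B\'ezout-type inequalities and the uniform cover inequalities for
convex bodies all bound one product of mixed volumes by a constant multiple of another. We prove that, in every
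dimension $n\gr 3$ and for a fixed number of bodies, no algorithm can decide whether an inequality of this form is true.
It follows that there is no effective system of inequalities from which all the true ones can be derived. We also prove that
polynomial inequalities between the volumes of the coordinate projections of one convex body are undecidable.
\end{abstract}

\section{Introduction}

Let $\cC$ be an $(n-2)$-tuple of compact convex sets in $\R^n$ and write $V(K,L)$ for the mixed volume $V(K,L,\cC)$.
The classical Aleksandrov-Fenchel inequality asserts that
\begin{equation}\label{eq:AF}V(A,A)V(K,K)\ls V(A,K)^2\end{equation}
for all compact convex sets $A$ and $K$. Starting from a lemma of \cite{FGM}, Brazitikos, Giannopoulos and
Liakopoulos \cite{BGL} observed that one also has
\begin{equation}\label{eq:BGL}V(A,A)V(K,L)\ls 2V(A,K)V(A,L).\end{equation}
When $\cC=(A,\ldots ,A)$ and $K,L$ are orthogonal segments, this is the local Loomis-Whitney inequality of \cite{GHP}.
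The same authors proved restricted versions, for convex bodies, of the uniform cover inequality of Bollob\'as and
Thomason \cite{BT}, and asked for the best constant in the B\'ezout-type inequality
\begin{equation}\label{eq:SZ}|A|^{r-1}V(K_1,\ldots ,K_r,A[n-r])\ls c_r\prod_{i=1}^rV(K_i,A[n-1])\end{equation}
of Soprunov and Zvavitch \cite{SZ}. We refer to \cite{SSZ}, \cite{HHSW}, \cite{HMWX} and \cite{LW} for later work in this direction.

All these inequalities have the same shape. By a {\it ratio} in $m$ bodies we mean an expression
$$R(K_1,\ldots ,K_m)=\gamma\prod_{1\ls i_1\ls\cdots\ls i_n\ls m}V(K_{i_1},\ldots ,K_{i_n})^{a_{i_1\ldots i_n}},$$
with $\gamma >0$ rational and with integer exponents, which is homogeneous of degree zero in each $K_i$. A {\it multiplicative
inequality} is the statement that $R\ls 1$ for all convex bodies $K_1,\ldots ,K_m$ in $\R^n$.

The underlying problem, which goes back to Aleksandrov, Heine and Shephard (see \cite{Huh}), is to find all the
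inequalities that mixed volumes satisfy. Complete answers are known for two bodies in $\R^n$ (Shephard \cite{Sh}), and for
three and four bodies in the plane (Heine \cite{He}, Averkov and Soprunov \cite{AS}). The areas of the coordinate projections
of a convex body in $\R^4$ were characterized in \cite{HHMWW}. For projections of compact sets that need not be convex,
Leader, Randelovi\'c and R\"aty \cite{LRR} proved that every true multiplicative inequality follows from the uniform cover
inequalities. For mixed discriminants and for Lorentzian polynomials, two standard algebraic models of mixed volumes,
any given inequality can be checked by Tarski's algorithm \cite{Ta}.

Our main result shows that nothing of this kind is possible for mixed volumes, already in $\R^3$, and even if one is only
interested in multiplicative inequalities.

\begin{theorem}\label{th:1}For every $n\gr 3$ there exists $m$ with the following property: no algorithm can decide, given
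a ratio $R$ in $m$ bodies, whether $R(K_1,\ldots ,K_m)\ls 1$ for all convex bodies $K_1,\ldots ,K_m$ in $\R^n$.
\end{theorem}

In fact, every recursively enumerable set can be read off from the best constants in a one-parameter family of such inequalities.
For $k\gr 1$ we set
$$\gamma_k=\Big(1+\frac{1}{2k}\Big)^{2k+1}\Big(1-\frac{1}{2k}\Big)^{2k-1}.$$

\begin{theorem}\label{th:2}Let $n\gr 3$ and let $\cH$ be a recursively enumerable set of positive integers. There exist $m$ and two
ratios $F,G$ in $m$ bodies such that, for every $k\gr 1$,
\begin{equation}\label{eq:main}\sup F^kG=\gamma_k\quad\hbox{if }k\notin\cH ,\qquad\qquad \sup F^kG>\gamma_k\quad\hbox{if }k\in\cH ,\end{equation}
where the supremum is over all $m$-tuples of convex bodies in $\R^n$.
\end{theorem}

Theorem \ref{th:1} follows if we choose $\cH$ to be non-recursive. With this choice we also get the next consequence.

\begin{corollary}\label{cor:1}Let $n\gr 3$ and let ${\cal S}$ be any recursively enumerable family of true polynomial inequalities,
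with integer coefficients, between mixed volumes in $\R^n$. Then there is a true multiplicative inequality which is not implied
by any finite part of ${\cal S}$, the mixed volumes being regarded as positive real variables.
Moreover, if {\rm ZFC} is consistent then there is a true multiplicative inequality in $\R^n$ which has no proof in {\rm ZFC}.
\end{corollary}

In the last part of the article we turn to coordinate projections. For $\sigma\subseteq [n]=\{1,\ldots ,n\}$ let
$P_{\sigma }$ be the orthogonal projection onto ${\rm span}\{e_j:j\in\sigma\}$.

\begin{theorem}\label{th:3}There exists $n$ with the following property: no algorithm can decide, given a polynomial $f$
with integer coefficients, whether $f\big((|P_{\sigma }(K)|)_{\emptyset\neq\sigma\subseteq [n]}\big)\gr 0$ for every convex body $K$ in $\R^n$.
\end{theorem}

To our knowledge, no undecidability result was available for inequalities of this type. The closest result in convexity
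is the theorem of Chan and Pak \cite{CP} on the computational hardness of recognizing equality in \eqref{eq:AF} for given polytopes.
Our overall strategy is the one used by Hatami and Norine \cite{HN} for graph densities: one finds a copy of the integers among the
extremizers of known inequalities, penalizes the distance from these extremizers, and appeals to the solution of Hilbert's tenth problem.
Arithmetic is encoded by the projective constructions of von Staudt, as in Mn\"ev's universality theorem \cite{Mn}.

Two further ingredients are needed. First, a multiplicative inequality does not allow us to add penalty terms, and it is not obvious how it
can express that a mixed volume vanishes. In Section 3 we show that the equality cases of \eqref{eq:BGL} and of a refinement of it
can force any prescribed mixed volume to vanish, with a linear error, and can keep others away from zero. Second, we need the integers.
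In Section 4 we find them in the following fact: if $\epsilon ,\xi >0$, a cylinder in $\R^3$ with axis $(\xi ,0,1)$ and base parallel to
$\{x_2=x_1+\epsilon x_3\}$ can have equal projections on the $(x_3,x_1)$-plane and the $(x_3,x_2)$-plane only if $\xi /\epsilon $ is an integer.
Theorem \ref{th:2} is proved in Section 5 and Theorem \ref{th:3} in Section 6.

\section{Notation and background information}

A convex body is a compact convex set with non-empty interior. We write $B_2^n$ for the Euclidean unit ball, $d_H$ for the Hausdorff distance,
$K[j]$ for $j$ copies of $K$, and $|\cdot |$ both for volume in the appropriate dimension and for the Euclidean norm. The letters $c,C$ denote
positive constants whose value may change from one occurrence to the next, and $O(\delta )$ is a quantity bounded by $C\delta $ in absolute value.
The constants may depend on $n$ and on the fixed data of our constructions, but never on the bodies or on the integer $k$ of Theorem \ref{th:2}.

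Mixed volumes are symmetric, multilinear, monotone and translation invariant. They are positive on convex bodies and Lipschitz with respect to $d_H$
on sets of bounded diameter. A ratio does not change if we translate or dilate one of the bodies, or if we apply the same
invertible linear map to all of them. We need some special cases of the projection formula \cite[Theorem 5.3.1]{Sch}. We have
\begin{equation}\label{eq:proj}n!\,V(K,[0,v_2],\ldots ,[0,v_n])=|\varphi (K)|\qquad\hbox{and}\qquad nV(K[n-1],[0,w])=|w|\,|P_{w^{\perp }}(K)|,\end{equation}
where $\varphi =\det (\cdot ,v_2,\ldots ,v_n)$. Also, $\frac{n!}{2}V(K,L,[0,e_3],\ldots ,[0,e_n])$ is the mixed area of the projections of $K$ and $L$
onto ${\rm span}\{e_1,e_2\}$. Finally, $V([0,u],[0,v],\cC )$ depends only on $\cC$ and $u\wedge v$, and vanishes if $u=v$.

Saroglou, Soprunov and Zvavitch \cite{SSZ} proved that, for all convex bodies $K,L_1,\ldots ,L_n$ in $\R^n$,
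\begin{equation}\label{eq:SSZ}|K|\,V(L_1,\ldots ,L_n)\ls nV(K[n-1],L_1)\,V(K,L_2,\ldots ,L_n).\end{equation}
For convex bodies $K,L$ in the plane, Bonnesen's inequality (see the notes to \cite[Section 7.2]{Sch}) states that
$V(K,L)^2-|K||L|\gr\frac14|L|^2(r_+-r_-)^2$, where $r_-$ and $r_+$ are the inradius and the circumradius of $K$ relative to $L$. Hence, for some $v\in\R^2$,
\begin{equation}\label{eq:bon}d_H(K,r_-L+v)\ls (r_+-r_-)\,\diam (L)\ls\frac{2\,\diam (L)}{|L|}\sqrt{V(K,L)^2-|K||L|}.\end{equation}
If $K\subseteq L$ are convex bodies in $\R^n$ then, shrinking $L$ towards a point of $L$ farthest from $K$, we see that
\begin{equation}\label{eq:haus}d_H(K,L)^n\,|L|\ls\diam (L)^n\,(|L|-|K|).\end{equation}

Fix an $(n-2)$-tuple $\cC$, write $V(K,L)=V(K,L,\cC )$, and define
$$\rho_{\cC }(A;K,L)=\frac{V(A,A)V(K,L)}{V(A,K)V(A,L)},\qquad\qquad\alpha_{\cC }(A,K)=\rho_{\cC }(A;K,K)=\alpha_{\cC }(K,A).$$
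We omit $\cC$ when it is understood. Thus, \eqref{eq:AF} and \eqref{eq:BGL} say that $\alpha\ls 1$ and $\rho\ls 2$.
The bilinear form $b(K,L)=V(A,K)V(A,L)-V(A,A)V(K,L)$ satisfies $b(K,K)\gr 0$ and
\begin{equation}\label{eq:FGM}b(K,L)^2\ls b(K,K)\,b(L,L)\end{equation}
for all compact convex sets; see \cite{FGM} or the proof of \cite[Lemma 5.1]{BGL}.

\begin{lemma}\label{lem:rho}If $A,A',K,L,D$ and the members of $\cC$ are convex bodies, then
\begin{align}
\label{eq:r1}\rho (A;K,L)&\ls 2-\sqrt{\alpha (A,K)\alpha (A,L)},\\
\label{eq:r2}\rho (A;K,L)&\ls 2\big(2-\rho (A;K,D)\big)+2\big(2-\rho (A;L,D)\big),\\
\label{eq:r3}\rho (A';K,L)&\gr\tfrac14\,\alpha (A,A')\,\rho (A;K,L).
\end{align}
\end{lemma}

\begin{proof}By \eqref{eq:FGM} we have $\rho (A;K,L)\ls 1+\sqrt{(1-\alpha (A,K))(1-\alpha (A,L))}$, and \eqref{eq:r1} follows from the
Cauchy-Schwarz inequality. By \eqref{eq:FGM} again, $b$ is positive semidefinite on formal differences of convex sets. So every matrix
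$(1-\rho (A;K_i,K_j))_{i,j}$ is positive semidefinite. Testing the matrix of $(K,L,D)$ on the vector $(1,1,2)$, and using $\rho\gr 0$ on the diagonal, we get \eqref{eq:r2}.
Finally, \eqref{eq:r3} follows from $\rho\ls 2$ and the identity
$\rho (A';K,L)\,\rho (A;A',K)\,\rho (A;A',L)=\alpha (A,A')\,\rho (A;K,L)$.
\end{proof}

From logic we use the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Ma}: for every recursively enumerable set $\cH$ of positive integers
there is a polynomial $\Phi\in {\mathbb Z}[y_1,\ldots ,y_r]$ such that $k\gr 1$ belongs to $\cH$ if and only if $\Phi (k,y_2,\ldots ,y_r)=0$ for some
integers $y_2,\ldots ,y_r\gr 0$.

\section{Forcing a mixed volume to be small or large}

Let $n\gr 3$. A {\it system} is a finite list of ratios $R_j$, each of which is at most $1$ on all tuples of convex bodies. Its {\it deficit} is
$$\Delta =-\sum_j\log R_j\gr 0.$$
Note that $e^{-\Delta }$ is itself a ratio. A tuple of compact convex sets is {\it extremal} if all the mixed volumes that occur
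in the $R_j$ are positive and $R_j=1$ for all $j$. One of the variables, denoted by $Q$, serves as a unit of measurement. A tuple of convex bodies is
{\it normalized} if $B_2^n\subseteq Q\subseteq nB_2^n$ and all the other bodies have diameter $1$. By John's theorem, every tuple of convex bodies
can be normalized without changing the value of any ratio.

Our first system keeps a body at a bounded distance from $Q$, while leaving it free to move. It behaves like a chain of three rigid bars.

\begin{lemma}\label{lem:near}For every $\eta >0$ there is a system $N_{\cC }(K)$, in the variables $K,Q,\cC$ and five auxiliary variables, with the following properties.
\begin{enumerate}
\item[{\rm (i)}] For all convex bodies, $\alpha_{\cC }(K,Q)\gr ce^{-\Delta }$.
\item[{\rm (ii)}] If $Q=[0,1]^n$, if $K$ and the members of $\cC$ are compact convex sets of diameter at most $1/\eta $, and if $V(K,K,\cC )\gr\eta $,
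then the auxiliary sets can be chosen so that the tuple is extremal.
\end{enumerate}
\end{lemma}

\begin{proof}Let $p>2$ be an integer, to be chosen depending on $n$ and $\eta $. The maximum $\theta_p$ of $(2-s)^ps^2$ on $[0,1]$ is attained at $s=4/(p+2)$, and it is rational.
By \eqref{eq:r1},
$$B(A;K,L):=\theta_p^{-1}\rho (A;K,L)^p\,\alpha (A,K)\,\alpha (A,L)\ls 1.$$
If $\alpha (K,L)=4/p^2$ then equality holds for some $A$. Indeed, keeping $\cC$ fixed we may assume that $V(K,K)=V(L,L)=1$ and $V(K,L)=p/2$, and then $A=K+L$ gives
$\alpha (A,K)=\alpha (A,L)=4/(p+2)$ and $\rho (A;K,L)=2-4/(p+2)$.

The system $N_{\cC }(K)$ consists of $B(A_1;K,K')$, $B(A_2;K',Q')$ and $B(A_3;Q',Q)$. A special case of \eqref{eq:r3} is
$\alpha (K,L)\gr\frac14\alpha (A,K)\alpha (A,L)$. Since $\rho\ls 2$, this gives $\alpha (K,L)\gr cB(A;K,L)$, and two more applications of it prove (i).

For (ii) it is enough to find $K',Q'$ with $\alpha (K,K')=\alpha (K',Q')=\alpha (Q',Q)=4/p^2$. The constants in the rest of the proof do not depend on $p$.
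By monotonicity $V(Q,Q)\gr c$. Since $Q$ is the sum of the segments $[0,e_i]$, we may assume that $V([0,e_1],[0,e_2])\gr c$.
Let $J_{\theta }=[0,e_1\cos\theta +e_2\sin\theta ]$. Then $V(J_{\theta },J_{\theta +\pi /2})\gr c$, and \eqref{eq:BGL} shows that
$V(K,J_{\theta })$ and $V(Q,J_{\theta })$ lie in $[c,C]$ for all $\theta $. Keeping $\cC$ fixed, we dilate $K$ and $Q$ by bounded factors so that $V(K,K)=V(Q,Q)=1$, and we set
$$K'=K+\frac{a}{V(K,J_0)}J_0,\qquad\qquad Q'_{\theta }=Q+\frac{a}{V(Q,J_{\theta })}J_{\theta }.$$
Then $V(K',K')=V(Q'_{\theta },Q'_{\theta })=1+2a$ and $\alpha (K,K')=\alpha (Q,Q'_{\theta })=(1+2a)/(1+a)^2$. The last quantity equals $4/p^2$ for some $a\gr cp^2$.
The continuous function $\theta\mapsto V(K',Q'_{\theta })/(1+2a)$ is at most $C$ at $\theta =0$, because $V(J_0,J_0)=0$, and it is at least $cp^2$ at $\theta =\pi /2$.
If $p$ is large enough it takes the value $p/2$, and this gives $Q'$.
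\end{proof}

In the next proposition, the arguments of a mixed volume may be repeated and may include $Q$.

\begin{proposition}\label{prop:force}Let $\eta >0$ and let ${\sf V}$ be a mixed volume of one of the types
$${\rm (Z)}\ \ V(K,L,\cC ),\qquad\qquad {\rm (P_1)}\ \ V(L_1,\ldots ,L_n),\qquad\qquad {\rm (P_2)}\ \ V(K[n-1],L).$$
For each type there is a system, in the arguments of ${\sf V}$, in $Q$ and in some auxiliary variables, with the following properties.
\begin{enumerate}
\item[{\rm (i)}] For normalized convex bodies we have ${\sf V}\ls C\Delta e^{\Delta }$ in case {\rm (Z)}, and ${\sf V}\gr ce^{-C\Delta }$ in cases ${\rm (P_1)}$ and ${\rm (P_2)}$.
\item[{\rm (ii)}] Let $Q=[0,1]^n$ and let the arguments of ${\sf V}$ be compact convex sets of diameter at most $1/\eta $. In case {\rm (Z)} assume that ${\sf V}=0$ and that
$V(K,Q,\cC ),V(L,Q,\cC )\gr\eta $. In the other cases assume that ${\sf V}\gr\eta $, and in case ${\rm (P_1)}$ also that the $L_i$ are segments.
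Then the auxiliary sets can be chosen so that the tuple is extremal.
\end{enumerate}
\end{proposition}

\begin{proof}We use Lemma \ref{lem:near} with a sufficiently small parameter, depending on $n$ and $\eta $.

In case (Z) the system consists of $\frac12\rho (A;K,D)$, $\frac12\rho (A;L,D)$ and $N_{\cC }(A)$, where $A$ and $D$ are auxiliary.
From \eqref{eq:r2} we get $\rho (A;K,L)\ls 4\Delta $, and then \eqref{eq:r3} gives $\rho (Q;K,L)\ls C\Delta e^{\Delta }$.
Since $V(Q,K)\ls CV(Q,Q)$ and $V(Q,L)\ls C$, this proves (i).

Under the assumptions of (ii) we have $V(Q,Q)>0$ by monotonicity, and \eqref{eq:FGM} with $A=Q$ shows that $V(K,K)=0$. Choose $D=[0,e_i]$ with $V(K,D)\gr\eta /n$ and set $A=K+D$. Then
$$V(A,A)=2V(K,D),\qquad V(A,K)=V(A,D)=V(K,D),\qquad V(A,L)=V(L,D).$$
Also $V(A,L)>0$, because $V(A,A)V(L,Q)\ls 2V(A,L)V(A,Q)$. Hence $\rho (A;K,D)=\rho (A;L,D)=2$, and Lemma \ref{lem:near}\,(ii) applies to $A$.

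For the other two cases, if ${\cal T}$ is a subtuple of the arguments of ${\sf V}$ we write $v({\cal T})=V({\cal T},Q,\ldots ,Q)$. In every subtuple with at least
two entries we select two entries $M,M'$. If ${\cal T}$ consists of the remaining ones and $\cC =({\cal T},Q,\ldots ,Q)$, then
\begin{equation}\label{eq:rec}v({\cal T},M,M')\,v({\cal T})=\rho_{\cC }(Q;M,M')\,v({\cal T},M)\,v({\cal T},M').\end{equation}
In case ${\rm (P_1)}$ we include in the system $\frac12\rho_{\cC }(A;M,M')$ and $N_{\cC }(A)$, with a new auxiliary variable $A$ for each subtuple.
In case ${\rm (P_2)}$ we select $M=M'=K$, except for the subtuple $(K,L)$ where $M=K$ and $M'=L$, and we include $N_{\cC }(K)$.
In both cases \eqref{eq:r3} gives $\rho_{\cC }(Q;M,M')\gr ce^{-\Delta }$; in the second we use that $\rho_{\cC }(K;K,M')=1$.
For normalized bodies $v({\cal T})\ls C$ for all ${\cal T}$, and $v({\cal T})\gr c$ if ${\cal T}$ has one entry. So, (i) follows from \eqref{eq:rec} by induction.

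Under the assumptions of (ii), monotonicity gives $v({\cal T})\gr c$ for all subtuples. In case ${\rm (P_1)}$ we take $A=M+M'$, so that $\rho_{\cC }(A;M,M')=2$
and $V(A,A,\cC )\gr c$. In case ${\rm (P_2)}$ we have $V(K,K,\cC )\gr c$ for each $\cC$ that occurs, since $n-1\gr 2$. It remains to apply Lemma \ref{lem:near}\,(ii).
\end{proof}

\section{Cylinders with two equal projections}

For $x\in\R^n$ we set $\pi_1(x)=(x_3,x_1)$ and $\pi_2(x)=(x_3,x_2)$. Given $\epsilon \gr 0$, let $\varphi (x)=x_1-x_2+\epsilon x_3$ and let $T(a,b)=(a,b+\epsilon a)$.
Consider a cylinder $X=X_0+t[0,w]$, where $X_0\subset\ker\varphi $ and the first three coordinates of $w$ are $(\xi ,0,1)$. If $Z=\pi_1(X_0)$ then
\begin{equation}\label{eq:two}\pi_1(X)=Z+t[0,(1,\xi )]\qquad\hbox{and}\qquad\pi_2(X)=TZ+t[0,(1,0)].\end{equation}
These two sets can coincide when $\xi =l\epsilon $ for some positive integer $l$. Namely, let $Q_0=\sum_{i\gr 4}[0,e_i]$ and
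\begin{equation}\label{eq:model}X=\epsilon\sum_{j=0}^{l-1}[0,(j\epsilon ,(j+1)\epsilon ,1)]+Q_0+\epsilon [0,(\xi ,0,1)],\qquad
Y=\epsilon\sum_{j=0}^{l}[0,(j\epsilon ,j\epsilon ,1)]+Q_0.\end{equation}
Then $Y\subset\{x_1=x_2\}$ and $\pi_1(X)=\pi_1(Y)=\pi_2(Y)=\pi_2(X)$. Here $|Z|=(\xi^3-\xi\epsilon^2)/6$. So, if $1\ls\xi\ls 2$ and $\epsilon\ls 1/4$, then $|Z|\gr 1/8$
and the diameters of $X$ and $Y$ are bounded independently of $\epsilon $. The next lemma is a quantitative converse.

\begin{lemma}\label{lem:int}Let $0<\epsilon\ls 1$, $0\ls\xi\ls 3$ and $t\gr 0$. Let $Z$ be a convex body in the plane with $\diam (Z)\ls\beta $ and $|Z|\gr 1/\beta $.
If $Z+t[0,(1,\xi )]$ is within Hausdorff distance $\nu $ of a translate of $TZ+t[0,(1,0)]$, then
$$\epsilon^3\sin^2(\pi\xi /\epsilon )\ls C\nu ,$$
where $C$ depends only on $\beta $.
\end{lemma}

\begin{proof}The two sets have the same projection onto the first axis, so the translation vector $(v_1,v_2)$ satisfies $|v_1|\ls\nu $.
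Let $h(s)=h_Z(s,-1)$, where $h_Z$ is the support function of $Z$, and let $\mu =h''$, a positive measure on $\R $. Since $h_{TZ}(s,-1)=h(s-\epsilon )$, the function
$$e(s)=h(s)-h(s-\epsilon )-ts_++t(s-\xi )_++v_2$$
satisfies $|e(s)|\ls 2\nu (1+|s|)$. The derivative of $h(s)-h(s-\epsilon )$ is $\mu ((s-\epsilon ,s])$ almost everywhere. Integrating over $[a,b]$ we get
\begin{equation}\label{eq:mass}\epsilon\,\mu ([a,b-1])\ls t\,\big|[a,b]\cap [0,\xi ]\big|+2\nu (2+|a|+|b|).\end{equation}
The projection of $Z$ onto the first axis has length at least $\beta^{-2}$. Hence, for $s>0$,
$$s\,\mu ([-s,s])\gr h(s)+h(-s)-2h(0)\gr\beta^{-2}s-2\beta .$$
Choosing $s=4\beta^3$ and $[a,b]=[-s,s+1]$ in \eqref{eq:mass} we obtain
\begin{equation}\label{eq:t}\epsilon\ls C(t+\nu ).\end{equation}
Choosing $[a,b]=[-3,0]$ and $[a,b]=[\xi ,\xi +3]$ we see that the set $\Omega =[-3,-1]\cup [\xi ,\xi +2]$ satisfies $\mu (\Omega )\ls C\nu /\epsilon $.

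Let $\chi :\R\to [0,1]$ be smooth, equal to $1$ on $[-1,\xi +1]$ and supported in $[-2,\xi +2]$, with $|\chi '|,|\chi ''|\ls C$. Set
$\psi (s)=\chi (s)\sin^2(\pi s/\epsilon )$. Integration by parts gives
$$\int\psi ''(s)e(s)\,ds=\int\big(\psi (s)-\psi (s+\epsilon )\big)\,d\mu (s)+t\sin^2(\pi\xi /\epsilon ).$$
The left hand side is $O(\nu /\epsilon^2)$. The integrand on the right is bounded by $1$ in absolute value and, by periodicity, it vanishes outside $\Omega $.
Therefore $t\sin^2(\pi\xi /\epsilon )\ls C\nu /\epsilon^2$, and the lemma follows from \eqref{eq:t}.
\end{proof}

\section{Multiplicative inequalities for mixed volumes}

Fix $n\gr 3$ and $\cH$, and let $\Phi $ be a polynomial which defines $\cH$ as in Section 2. We may assume that its degree $d$ is positive. We set
$N=(2n+2)(d+4)$ and consider the homogeneous polynomial $\widetilde{\Phi }(\epsilon ,z)=\epsilon^d\Phi (z/\epsilon )$ and the conditions
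\begin{equation}\label{eq:cond}0\ls\epsilon\ls\tfrac14,\qquad 0\ls\tau\ls\tfrac12,\qquad 0\ls z_1,\ldots ,z_r\ls 1,\qquad 2\tau z_1=\epsilon ,\qquad\widetilde{\Phi }(\epsilon ,z)=0.\end{equation}
We replace each inequality $f\gr 0$ by an equation $f=\zeta^2$ with a new unknown $\zeta $, and we introduce one unknown for each intermediate result in the evaluation
of the polynomials. This produces a finite set ${\cal E}$ of equations of the form $t_i=t_jt_l+t_h$ in the quantities $t_0=0$, $t_1=1$, $t_2,\ldots ,t_{\ell }$.
(The number $-1$ is obtained from an equation $t_0=t_1t_1+t_h$.) We arrange that $\tau $ and the $z_i$ are among the unknowns, and that
\begin{equation}\label{eq:names}t_2=\epsilon ,\qquad t_3=1+\tau ,\qquad t_4=1-\tau ,\qquad t_5=1+\epsilon^N,\qquad t_{5+i}=1+z_i\quad (1\ls i\ls r)\end{equation}
are among the computed quantities. Every solution of \eqref{eq:cond} extends to a solution of ${\cal E}$ with $|t_i|\ls C$. Conversely, if bounded numbers $t_i$
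satisfy ${\cal E}$ up to $O(\delta )$, then \eqref{eq:cond} and \eqref{eq:names} hold up to $O(\delta )$. Let ${\cal J}=\{1\}\cup\{6,\ldots ,5+r\}$.

\medskip

\noindent{\bf The system.} The main variables are $Q$, the sets $X_j,Y_j$ for $j\in {\cal J}$, and the {\it segment variables}
$$I_{ij},\quad S_i\quad (0\ls i,j\ls\ell ),\qquad S_{\infty },\qquad U_4,\ldots ,U_n.$$
The intended values of the segment variables are
\begin{equation}\label{eq:intended}I_{ij}=[0,(t_i,t_j,1)],\qquad S_i=[0,(1,t_i,0)],\qquad S_{\infty }=[0,(0,1,0)],\qquad U_i=[0,e_i].\end{equation}
We write ${\cal U}=(U_4,\ldots ,U_n)$, which is empty if $n=3$, and $[K,L,M]=V(K,L,M,{\cal U})$. When such a bracket is of type (Z), its first two entries are the sets $K,L$ of
Proposition \ref{prop:force}. Our system is the union of the following ones, with disjoint sets of auxiliary variables.
\begin{enumerate}
\item[(a)] The systems of type (Z) for $V(K,K,Q[n-2])$, where $K$ is any segment variable.
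\item[(b)] The systems of type ${\rm (P_1)}$ for
$$[I_{ij},S_0,S_{\infty }],\quad [S_i,S_{\infty },I_{00}],\quad [I_{11},S_0,I_{00}],\quad [I_{11},S_{\infty },I_{00}],\quad [S_1,S_0,I_{00}].$$
\item[(c)] The systems of type (Z) for
$$[S_i,S_0,S_{\infty }],\quad [I_{ij},I_{ii},S_{\infty }],\quad [I_{ij},I_{jj},S_0],\quad [I_{1i},I_{00},S_i],\quad [I_{ii},I_{00},S_1],$$
and for $[I_{ji},I_{0h},S_l]$ whenever $t_i=t_jt_l+t_h$ is an equation of ${\cal E}$.
\item[(d)] For $j\in {\cal J}$, the systems of type ${\rm (P_2)}$ for $V(X_j[n-1],I_{j0})$ and $V(Y_j[n-1],Q)$, and of type (Z) for $[Y_j,I_{00},S_1]$.
\item[(e)] For $j\in {\cal J}$, the three ratios
$$\frac{|X_j|\,[I_{j0},I_{02},S_1]}{nV(X_j[n-1],I_{j0})\,[X_j,I_{02},S_1]},\qquad\alpha_{(S_{\infty },{\cal U})}(X_j,Y_j),\qquad\alpha_{(S_0,{\cal U})}(X_j,Y_j),$$
which are at most $1$ by \eqref{eq:SSZ} and \eqref{eq:AF}.
\end{enumerate}
The parameter $\eta $ is fixed in the proof of Lemma \ref{lem:lower}, and it depends only on $n$ and ${\cal E}$. Let $\Delta $ be the deficit of the whole system. It dominates the deficit of every part, so
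Proposition \ref{prop:force}\,(i) holds with this $\Delta $. We define the cross-ratios
$$W_i=\frac{[S_i,S_0,I_{00}]\,[S_1,S_{\infty },I_{00}]}{[S_i,S_{\infty },I_{00}]\,[S_1,S_0,I_{00}]},$$
which are equal to $|t_i|$ for the segments \eqref{eq:intended}. Finally, we set $F=W_3^2W_4^2e^{-M\Delta }$ and $G=W_3W_5/W_4$, where $M$ is a large integer that will be chosen at the end. Thus,
\begin{equation}\label{eq:FG}F^kG=W_3^{2k+1}W_4^{2k-1}W_5\,e^{-kM\Delta }.\end{equation}

\begin{lemma}\label{lem:lower}We have $\sup F^kG\gr\gamma_k$ for all $k\gr 1$, with strict inequality if $k\in\cH$.\end{lemma}

\begin{proof}Let $k\in\cH$ and let $\Phi (y)=0$, where $y_1=k$ and $y_2,\ldots ,y_r\gr 0$ are integers. Choose $\epsilon\ls 1/4$ so that $1/\epsilon $ is an integer greater than all the $y_i$, and put
$z=\epsilon y$ and $\tau =1/(2k)$. Extend this solution of \eqref{eq:cond} to a solution of ${\cal E}$. We take $Q=[0,1]^n$ and the segments \eqref{eq:intended}.
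For $j\in {\cal J}$, the number $\xi =t_j\in [1,2]$ is a multiple of $\epsilon $, and we define $X_j,Y_j$ by \eqref{eq:model}.

All the diameters are bounded by a constant, and all the mixed volumes of type (Z) vanish. The brackets in (b) are equal to $1/n!$.
The mixed volumes of type ${\rm (P_2)}$ are at least $1/(8n)$, because $|Z|\gr 1/8$. The quantities $V(K,Q,\cC )$ and $V(L,Q,\cC )$ of Proposition \ref{prop:force}\,(ii) are
at least $1/n!$; for the brackets, this follows from \eqref{eq:proj} if we replace $Q$ by a suitable edge. So we can fix $\eta $, independently of $k$, $y$ and $\epsilon $, in such a way that the systems (a)--(d) can be made extremal.
The first ratio in (e) equals $1$ by \eqref{eq:proj}, since $X_j$ is a cylinder with axis $I_{j0}$ whose base is parallel to $I_{02},S_1,{\cal U}$.
The other two equal $1$ because $\pi_i(X_j)=\pi_i(Y_j)$ for $i=1,2$. Hence $\Delta =0$ and
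$$F^kG=\gamma_k(1+\epsilon^N)>\gamma_k.$$
All the mixed volumes that occur in $F$ and $G$ are positive here. Therefore this value is a limit of values of $F^kG$ on tuples of convex bodies.

For an arbitrary $k$ we use the solution $\epsilon =0$, $z=0$, $\tau =1/(2k)$ of \eqref{eq:cond}, together with $Y_j=S_1+I_{00}+Q_0$ and $X_j=Y_j+\delta I_{j0}$, where $0<\delta <1$.
The same bounds hold. So all the ratios of the system can be made equal to $1$, except for the ratios $\alpha $ in (e), which tend to $1$ as $\delta\to 0$. Then $F^kG\to\gamma_k$.
\end{proof}

Next, we show that every tuple with a small deficit carries an approximate solution of ${\cal E}$, which is approximately integral.

\begin{lemma}\label{lem:stab}There exists $\Delta_0\in (0,1)$ with the following property. For every tuple of convex bodies with $\Delta\ls\Delta_0$ there are numbers $t_0=0$, $t_1=1$ and $t_2,\ldots ,t_{\ell }=O(1)$,
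which satisfy ${\cal E}$ up to $O(\Delta )$, such that $W_i=|t_i|+O(\Delta )$. Moreover, if $\epsilon =t_2>0$ then
\begin{equation}\label{eq:sin}\epsilon^3\sin^2(\pi t_j/\epsilon )\ls C\Delta^{\frac{1}{n+1}}\qquad (j\in {\cal J}).\end{equation}
\end{lemma}

\begin{proof}We may assume that the tuple is normalized. We decrease $\Delta_0$ whenever this is needed.

{\it Step 1: the segments.} Let $K$ be a segment variable. If a point of $K$ lies at distance $\delta $ from a fixed diameter of $K$, then $K$ contains a triangle of area $\delta /2$, and hence
$V(K,K,Q[n-2])\gr c\delta $. By (a), a translate of $K$ is within $O(\Delta )$ of a unit segment. We denote the corresponding unit vectors by $v_{ij}$, $s_i$, $s_{\infty }$ and $u_i$.
The determinants that correspond to (b) are then at least $c$ in absolute value, and those that correspond to (c) are $O(\Delta )$.

In particular, $s_0,s_{\infty },v_{00},u_4,\ldots ,u_n$ is a basis with determinant bounded away from zero, and by Cramer's rule the first three coordinates of $v_{11}$ in this basis have absolute values in $[c,C]$.
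We apply to all the bodies a linear map with bounded norm and bounded inverse, and we multiply each vector by a factor of absolute value in $[c,C]$, dilating the corresponding body accordingly.
This does not affect the ratios, and it changes our estimates by bounded factors. In view of (b), we can arrange that
$s_0=e_1$, $s_{\infty }=e_2$, $v_{00}=e_3$, $u_i=e_i$, and that the first three coordinates of $v_{ij}$ and $s_i$ are
$$(a_{ij},b_{ij},1)\quad\hbox{and}\quad (1,t_i,\omega_i),\qquad\hbox{with}\quad a_{11}=b_{11}=1.$$
All the coordinates are bounded. Up to $O(\Delta )$, the first five conditions in (c) read
$$\omega_i=0,\qquad a_{ij}=a_{ii},\qquad b_{ij}=b_{jj},\qquad b_{1i}=t_ia_{1i},\qquad b_{ii}=t_1a_{ii}.$$
They imply, up to $O(\Delta )$, first that $b_{ii}=t_i$ and $t_1=1$, and then that $(a_{ij},b_{ij})=(t_i,t_j)$. After moving the vectors by $O(\Delta )$, we may assume that $t_1=1$ and that their first
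three coordinates are exactly as in \eqref{eq:intended}. The last conditions in (c) now say that ${\cal E}$ holds up to $O(\Delta )$, and clearly $W_i=|t_i|+O(\Delta )$.

{\it Step 2: the cylinder.} Assume that $\epsilon >0$ and fix $j\in {\cal J}$. Write $X=X_j$, $Y=Y_j$, $\xi =t_j$ and $w=v_{j0}$. Since \eqref{eq:cond} and \eqref{eq:names} hold up to $O(\Delta )$, we have
$\epsilon\ls 1/2$ and $1/2\ls\xi\ls 3$. The functional $\varphi $ of Section 4 equals $\pm\det (\cdot ,v_{02},s_1,e_4,\ldots ,e_n)$, and $\varphi (w)=\xi +\epsilon $. Consider the cylinder
$$\widetilde{X}=(X+\R w)\cap\varphi^{-1}(\varphi (X))\supseteq X.$$
After a translation, $\widetilde{X}=X_0+t[0,w]$ with $X_0\subset\ker\varphi $ and $t=|\varphi (X)|/\varphi (w)\ls C$. By \eqref{eq:proj} and (d),
\begin{equation}\label{eq:cyl}|\widetilde{X}|=t\,nV(X[n-1],[0,w])\gr ct.\end{equation}
The first ratio in (e) is at least $1-\Delta $. Clearing its denominator and replacing the segment variables by the segments, we get $|\widetilde{X}|-|X|\ls C\Delta $.
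Since $d_H(X,\widetilde{X})\ls t|w|\ls C|\widetilde{X}|$, it follows from \eqref{eq:haus} that
\begin{equation}\label{eq:close}d_H(X,\widetilde{X})^{n+1}\ls C\Delta .\end{equation}
By \eqref{eq:cyl}, the base $X_0$ has $(n-1)$-dimensional volume at least $c$. It has bounded diameter and lies in the hyperplane $x_2=x_1+\epsilon x_3$, so $Z=\pi_1(X_0)$ has area at least $c$.
Then $|\pi_1(X)|,|\pi_2(X)|\gr c$, by \eqref{eq:two} applied to $\widetilde{X}$ and \eqref{eq:close}.

{\it Step 3: the two projections.} The last two ratios in (e) show that, for $i=1,2$,
$$V(\pi_i(X),\pi_i(Y))^2-|\pi_i(X)|\,|\pi_i(Y)|\ls C\Delta ,$$
where $V$ is the mixed area. By \eqref{eq:bon}, $\pi_i(Y)$ is within $O(\sqrt{\Delta })$ of a translate of $\lambda_i\pi_i(X)$, for some $\lambda_i>0$.
Comparing widths in the variable $x_3$ we get $\lambda_1-\lambda_2=O(\sqrt{\Delta })$. In particular, $Y$ is within $O(\lambda_1+\sqrt{\Delta })$ of a convex set of dimension at most $n-3$.
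So (d) gives $c\ls V(Y[n-1],Q)\ls C(\lambda_1+\sqrt{\Delta })$, and hence $\lambda_1\gr c$.

By the last condition in (d) and \eqref{eq:proj}, the oscillation of $x_1-x_2$ on $Y$ is $O(\Delta )$. Thus $\pi_1(Y)$ is within $O(\Delta )$ of a translate of $\pi_2(Y)$.
It follows that $\pi_1(X)$ is within $O(\sqrt{\Delta })$ of a translate of $\pi_2(X)$. Taking into account \eqref{eq:close} and \eqref{eq:two}, we may apply Lemma \ref{lem:int}
with $\nu =C\Delta^{1/(n+1)}$, and this proves \eqref{eq:sin}.
\end{proof}

\medskip

\noindent{\bf Proof of Theorem \ref{th:2}.} By Lemma \ref{lem:lower}, it remains to choose $M$ so that $F^kG\ls\gamma_k$ for all $k\notin\cH$. In view of \eqref{eq:FG}, it is enough to show that
\begin{equation}\label{eq:goal}W_3^{2k+1}W_4^{2k-1}W_5\ls\gamma_k\,e^{Ck\Delta }\end{equation}
for all such $k$ and all convex bodies. The function $g_k(s)=(2k+1)\log (1+s)+(2k-1)\log (1-s)$ satisfies $g_k''\ls -k$ on $(-1,1)$ and attains its maximum $\log\gamma_k$ at $s=1/(2k)$. Hence,
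\begin{equation}\label{eq:g}g_k(s)\ls\log\gamma_k-\frac12\Big(s-\frac{1}{2k}\Big)^2.\end{equation}
In particular, $\gamma_k\gr e^{g_k(0)}=1$.

The brackets in the denominator of $W_i$ appear in (b), so $W_i\ls Ce^{C\Delta }$ for all convex bodies. This proves \eqref{eq:goal} when $\Delta >\Delta_0$.

Let $\Delta\ls\Delta_0$, and let $\epsilon ,\tau ,z$ be the values given by Lemma \ref{lem:stab}. They satisfy \eqref{eq:cond} and \eqref{eq:names} up to $O(\Delta )$.
If $\Delta_0$ is small enough, we have $|\epsilon |\ls 1/2$, $|\tau |\ls 3/4$ and
\begin{equation}\label{eq:log}\log\big(W_3^{2k+1}W_4^{2k-1}W_5\big)\ls g_k(\tau )+\epsilon^N+Ck\Delta .\end{equation}
Let $\lambda >0$ be a small constant. If $\epsilon\ls 0$, or if $\Delta\gr\lambda^{2n+2}\epsilon^N$, then $\epsilon^N=O(\Delta )$, and \eqref{eq:goal} follows from \eqref{eq:g} and \eqref{eq:log}.
In the remaining case we have $\epsilon >0$ and
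$$\kappa :=\epsilon^{-2}\Delta^{\frac{1}{2n+2}}\ls\lambda\epsilon^{d+2}.$$
By \eqref{eq:sin}, each $t_j/\epsilon $ with $j\in {\cal J}$ is within $O(\kappa )$ of an integer. Since $z_i=t_{5+i}-t_1+O(\Delta )$ and $\Delta\ls\epsilon\kappa $, there are integers $y_i$ with $z_i/\epsilon =y_i+O(\kappa )$.
From \eqref{eq:cond} we get
$$\Phi (y)=\epsilon^{-d}\,\widetilde{\Phi }(\epsilon ,\epsilon y)=O(\epsilon^{-d}\kappa )=O(\lambda )\qquad\hbox{and}\qquad 2\tau y_1=1+O(\kappa ),$$
with constants independent of $\lambda $. So, if $\lambda $ is small enough, then
$$0\ls y_i\ls\frac{2}{\epsilon },\qquad y_1\gr 1,\qquad\Phi (y)=0,\qquad\Big|\tau -\frac{1}{2y_1}\Big|\ls\frac{\epsilon^2}{32}.$$
This shows that $y_1\in\cH$, and hence $y_1\neq k$. Then $\big|\frac{1}{2y_1}-\frac{1}{2k}\big|\gr\frac{1}{4y_1^2}\gr\frac{\epsilon^2}{16}$, and \eqref{eq:g} gives
$$g_k(\tau )\ls\log\gamma_k-2^{-11}\epsilon^4\ls\log\gamma_k-\epsilon^N,$$
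because $\epsilon\ls 1/2$ and $N\gr 15$. Together with \eqref{eq:log}, this proves \eqref{eq:goal}. $\hfill\Box $

\medskip

\noindent{\bf Proof of Corollary \ref{cor:1}.} Apply Theorem \ref{th:2} with a non-recursive set $\cH$, so that the complement of $\cH$ is not recursively enumerable.
By Tarski's theorem \cite{Ta}, implication between finitely many polynomial inequalities in real variables is decidable. So the integers $k$ for which $F^kG\ls\gamma_k$ is implied by a finite part of ${\cal S}$
form a recursively enumerable set. This set is contained in the complement of $\cH$, and therefore it misses some $k\notin\cH$.

The integers $k$ for which ZFC proves that $F^kG\ls\gamma_k$ also form a recursively enumerable set. If $k\in\cH$ then, by continuity, the inequality fails for some polytopes with rational vertices, and this can be
verified by a finite computation. So, if ZFC is consistent, this set is disjoint from $\cH$, and we conclude as before. $\hfill\Box $

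\section{Inequalities for coordinate projections}

Let $m,F,G$ be given by Theorem \ref{th:2} in dimension $3$, for a non-recursive set $\cH$. We write $v=v(K_1,\ldots ,K_m)$ for the vector of all the mixed volumes of $K_1,\ldots ,K_m\subset\R^3$.
Clearing denominators, we get a computable sequence of polynomials $f_k$ with integer coefficients, such that $f_k(v)\gr 0$ for all convex bodies if and only if $k\notin\cH$.

Let $q=3m$ and $n=4^q-1$. Let $\Lambda $ be an $n\times q$ matrix whose rows are all the non-zero vectors in $\{0,1,2,3\}^q$, the first $q$ rows being $e_1,\ldots ,e_q$.
We denote by $\Lambda_{\sigma }$ the submatrix with rows in $\sigma $, and we identify $\R^q$ with $(\R^3)^m$ through the blocks $\sigma_i=\{3i-2,3i-1,3i\}$.
For every non-zero $a\in\{0,1,2,3\}^m$ there is a set $\sigma (a)$ of three rows such that, up to their order, $\Lambda_{\sigma (a)}(x_1,\ldots ,x_m)=\sum a_ix_i$.

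For a compact convex set $K$ in $\R^n$, let $p_{\sigma }$ be the $|\sigma |$-dimensional volume of $P_{\sigma }(K)$. If $K=\Lambda (K_1\times\cdots\times K_m)$ then $p_{\sigma (a)}=|\sum a_iK_i|$.
By the polarization formula, $v$ is a fixed linear function, with rational coefficients, of the numbers $|\sum a_iK_i|$. For a general $K$, we let $\tilde{v}$ be the same linear function of the numbers $p_{\sigma (a)}$.
We also set $p=p_{[q]}$, $w=2+\sum_{i=1}^np_{\{i\}}$ and
$$E=\sum_{j>q}p_{[q]\cup\{j\}}^2+\sum_{|\sigma |=q}\big(p_{\sigma }-|\det\Lambda_{\sigma }|\,p\big)^2+\Big(p-\prod_{i=1}^mp_{\sigma_i}\Big)^2.$$

\begin{lemma}\label{lem:sim}There is a positive integer $b$ such that, for every convex body $K$ in $\R^n$, we can find convex bodies $K_1,\ldots ,K_m$ in $\R^3$, of diameter at most $w$, with
$$p^b\,|\tilde{v}-v(K_1,\ldots ,K_m)|^{2q+1}\ls w^{(q+1)b}E.$$
\end{lemma}

\begin{proof}We may assume that $0\in K$. Let $\Theta =w^{q+1}/p$. Since $p\ls w^q$, we have $\Theta\gr\max\{2,w,1/p\}$, so constants can be absorbed in powers of $\Theta $.
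The body $K_i$ will be the image of $P_{\sigma_i}(K)$ under a change of signs of the coordinates. For any such choice $|\tilde{v}-v|\ls\Theta^C$, so it is enough to achieve
$|\tilde{v}-v|\ls\Theta^CE^{1/(2q)}$. For the same reason, we may assume that $E\ls\Theta^{-C_0}$, where $C_0$ is a large constant.

Let $K_0=P_{[q]}(K)$. Choose $q+1$ points of $K$ whose projections are the vertices of a simplex of volume at least $cp$ in $K_0$. For $j>q$, let $l_j$ be the affine function of $x_1,\ldots ,x_q$ which agrees with $x_j$ at
these points. Adding any point $x\in K$ to them, we see that $cp\,|x_j-l_j(x)|\ls p_{[q]\cup\{j\}}\ls\sqrt{E}$. So there is an $n\times q$ matrix $\Lambda '$, with first rows $e_1,\ldots ,e_q$, such that
$K$ is within Hausdorff distance $\Theta^C\sqrt{E}$ of a translate of $\Lambda 'K_0$. Since $|P_{\sigma }(\Lambda 'K_0)|=|\det\Lambda '_{\sigma }|\,p$ for $|\sigma |=q$, the second sum in $E$ shows that
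$$\big|\,|\det\Lambda '_{\sigma }|-|\det\Lambda_{\sigma }|\,\big|\ls\Theta^C\sqrt{E}\qquad (|\sigma |=q).$$
Up to sign, these minors include all the entries and all the $2\times 2$ minors of the last $n-q$ rows. Change the signs of the columns of $\Lambda '$ so that the row which corresponds to $(1,\ldots ,1)$ becomes positive.
If another row of $\Lambda $ has two non-zero entries $s,s'$, then the corresponding entries of $\Lambda '$ now have the same sign. Otherwise, a $2\times 2$ minor would be close to $s+s'$ in absolute value, instead of $|s-s'|$.
Hence there are diagonal matrices $D,D'$ with diagonal entries $\pm 1$ such that $\|\Lambda '-D\Lambda D'\|\ls\Theta^C\sqrt{E}$.

Let $\Pi =P_{\sigma_1}(K)\times\cdots\times P_{\sigma_m}(K)\supseteq K_0$. The last term of $E$ and \eqref{eq:haus} give $d_H(K_0,\Pi )\ls\Theta^CE^{1/(2q)}$.
Define $K_1,\ldots ,K_m$ by $D'\Pi =K_1\times\cdots\times K_m$. Then $K$ is within $\Theta^CE^{1/(2q)}$ of a translate of $D\Lambda (K_1\times\cdots\times K_m)$.
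The map $D$ preserves the volumes of coordinate projections. So $p_{\sigma (a)}$ differs from $|\sum a_iK_i|$ by at most $\Theta^CE^{1/(2q)}$, and the lemma follows.
\end{proof}

\medskip

\noindent{\bf Proof of Theorem \ref{th:3}.} In Lemma \ref{lem:sim} we have $|v|,|\tilde{v}|\ls w^C$. Since $w\gr 2$, we can compute from $f_k$ an integer $l_k$ such that
$|f_k(\tilde{v})-f_k(v)|\ls w^{l_k}|\tilde{v}-v|$. Consider the inequality
\begin{equation}\label{eq:poly}p^bf_k(\tilde{v})^{2q+1}+w^{(2q+1)l_k+(q+1)b}E\gr 0.\end{equation}
After multiplication by a positive integer, its left hand side is a polynomial in the $p_{\sigma }$ with integer coefficients, which can be computed from $k$.

If $k\notin\cH$ then $f_k(v)\gr 0$, so $f_k(\tilde{v})\gr -w^{l_k}|\tilde{v}-v|$, and Lemma \ref{lem:sim} shows that \eqref{eq:poly} holds for every convex body $K$.
If $k\in\cH$, choose convex bodies $K_i$ with $f_k(v)<0$ and let $K=\Lambda (K_1\times\cdots\times K_m)$. Then $p>0$, $E=0$ and $\tilde{v}=v$, so \eqref{eq:poly} fails for $K$.
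By continuity it fails for the convex body $K+\delta B_2^n$ when $\delta >0$ is small. Thus an algorithm for these inequalities would decide membership in $\cH$. $\hfill\Box $

\begin{remark}\rm Our constructions use a large number of bodies in Theorem \ref{th:1} and a large dimension in Theorem \ref{th:3}; we have not tried to reduce them. The inequalities \eqref{eq:poly} are not multiplicative. We do not know whether
Theorem \ref{th:3} remains true for multiplicative inequalities between the $|P_{\sigma }(K)|$, and we have not treated the dual question for coordinate sections.
\end{remark}

\footnotesize
\begin{thebibliography}{99}

\bibitem{AS} G.~Averkov and I.~Soprunov, {\it Pl\"ucker-type inequalities for mixed areas and the Bezout mixed volume}, Int. Math. Res. Not. (2023).

\bibitem{BT} B.~Bollob\'as and A.~Thomason, {\it Projections of bodies and hereditary properties of hypergraphs}, Bull. London Math. Soc. {\bf 27} (1995), 417--424.

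\bibitem{BGL} S.~Brazitikos, A.~Giannopoulos and D-M.~Liakopoulos, {\it Uniform cover inequalities for the volume of coordinate sections and projections of convex bodies}, Adv. Geom. {\bf 18} (2018); arXiv:1606.03779.

\bibitem{CP} S.~H.~Chan and I.~Pak, {\it Equality cases of the Alexandrov-Fenchel inequality are not in the polynomial hierarchy}, Forum Math. Pi {\bf 12} (2024).

\bibitem{FGM} M.~Fradelizi, A.~Giannopoulos and M.~Meyer, {\it Some inequalities about mixed volumes}, Israel J. Math. {\bf 135} (2003), 157--179.

\bibitem{GHP} A.~Giannopoulos, M.~Hartzoulaki and G.~Paouris, {\it On a local version of the Aleksandrov-Fenchel inequality for the quermassintegrals of a convex body}, Proc. Amer. Math. Soc. {\bf 130} (2002), 2403--2412.

\bibitem{HN} H.~Hatami and S.~Norine, {\it Undecidability of linear inequalities in graph homomorphism densities}, J. Amer. Math. Soc. {\bf 24} (2011), 547--565.

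\bibitem{He} R.~Heine, {\it Der Wertvorrat der gemischten Inhalte von zwei, drei und vier ebenen Eibereichen}, Math. Ann. {\bf 115} (1938), 115--129.

\bibitem{HHMWW} D.~Huang, J.~Huh, M.~Micha{\l}ek, B.~Wang and S.~Wang, {\it Realizations of homology classes and projection areas}, arXiv:2505.08881.

\bibitem{HHSW} D.~Huang, J.~Huh, D.~Soskin and B.~Wang, {\it Bounded ratios for Lorentzian matrices}, Comm. Amer. Math. Soc., to appear.

\bibitem{Huh} J.~Huh, {\it Volume polynomials}, arXiv:2601.13249.

\bibitem{HMWX} J.~Huh, M.~Micha{\l}ek, B.~Wang and J.~Xiao, {\it Correlation inequalities for volume polynomials}, arXiv:2610.34562.

\bibitem{LW} D.~Langharst and S.~Wang, {\it The B\'ezout inequality for mixed volumes characterizes simplices}, arXiv:2609.20380.

\bibitem{LRR} I.~Leader, \v{Z}.~Randelovi\'c and E.~R\"aty, {\it Inequalities on projected volumes}, SIAM J. Discrete Math. {\bf 35} (2021).

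\bibitem{Ma} Yu.~V.~Matiyasevich, {\it Hilbert's Tenth Problem}, MIT Press, 1993.

\bibitem{Mn} N.~E.~Mn\"ev, {\it The universality theorems on the classification problem of configuration varieties and convex polytopes varieties}, Lecture Notes in Math. {\bf 1346}, Springer, 1988, 527--543.

\bibitem{SSZ} C.~Saroglou, I.~Soprunov and A.~Zvavitch, {\it Wulff shapes and a characterization of simplices via a Bezout type inequality}, Adv. Math. {\bf 357} (2019), 106789.

\bibitem{Sch} R.~Schneider, {\it Convex Bodies: The Brunn-Minkowski Theory}, second expanded edition, Cambridge University Press, 2014.

\bibitem{Sh} G.~C.~Shephard, {\it Inequalities between mixed volumes of convex sets}, Mathematika {\bf 7} (1960), 125--138.

\bibitem{SZ} I.~Soprunov and A.~Zvavitch, {\it Bezout inequality for mixed volumes}, Int. Math. Res. Not. (2016), 7230--7252.

\bibitem{Ta} A.~Tarski, {\it A Decision Method for Elementary Algebra and Geometry}, second edition, University of California Press, 1951.

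\end{thebibliography}

\medskip

\noindent{\bf Keywords:} Convex bodies, mixed volumes, Aleksandrov-Fenchel inequality, B\'ezout inequality, coordinate projections, undecidability.

\smallskip

\noindent{\bf 2020 MSC:} Primary 52A39; Secondary 52A40, 52A20, 03D35.

\end{document}
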